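# The Limited Scalability of Parallel Nonconvex Optimization: $n$ Workers Give a Speedup of $n^{3/d}$

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how many rounds $n$ parallel workers need to find an $\varepsilon$-stationary point of an $L$-smooth function on $\mathbb R^d$ with initial gap $\Delta$. Let $T:=L\Delta/\varepsilon^2$. Earlier work treats two extremes. If $d$ is polynomial in $T$, polynomially many workers do not improve on the $O(T)$ rounds of gradient descent. If $d$ is fixed, about $T^{(d-1)/2}$ workers finish in logarithmically many rounds. We determine the tradeoff in between. For every $n$ and every $d\ge\max\{2,\log T\}$, the optimal number of rounds is
$$\tilde\Theta\left(\frac{T}{n^{3/d}}+\frac{\sqrt T}{n^{1/d}}+1\right),$$
and in smaller dimensions $d\ge2$ this formula is correct up to a factor $T^{O(1/d)}$. The lower bound holds for all randomized methods. It uses a new "worst-case" function made of nested trenches and exponentially many decoys. The upper bound comes from a new method that uses random samples to certify that a multiscale grid search is affordable.

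## 1 Introduction

We consider the problem $\min_{x\in\mathbb R^d}f(x)$ under the usual conditions.

**Assumption 1.1.** $f$ is differentiable and $\|\nabla f(x)-\nabla f(y)\|\le L\|x-y\|$ for all $x,y$.

**Assumption 1.2.** $f(0)-\inf f\le\Delta$.

**Assumption 1.3.** In each round, each of $n$ workers evaluates $f$ and $\nabla f$ at one point. Communication and all other computation are free.

The task is to output $x$ with $\|\nabla f(x)\|\le\varepsilon$. Let $R$ be the least number of rounds in which a randomized method does this with probability at least $2/3$ for every such $f$. Throughout, $T:=L\Delta/\varepsilon^2\ge2$ and
$$\Psi:=\frac{T}{n^{3/d}}+\frac{\sqrt T}{n^{1/d}}.$$

### 1.1 Related work

**1. The dimension is huge.** Gradient descent gives $R=O(T)$ with one worker, which is optimal when $d$ is polynomially large in $T$ (Carmon et al., 2020). In the parallel model of Nemirovski (1994), Zhou et al. (2025) showed that $\Omega(\varepsilon^{-2})$ rounds remain necessary with $\mathrm{poly}(d)$ workers when $d=\tilde\Omega(\varepsilon^{-4})$. Liu (2026) proves high-dimensional round lower bounds for weakly convex functions.

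*Observation 1:* These constructions spend a new direction on every link of a chain. They do not apply when $d\ll T$.

**2. The number of workers is huge.** Following Vavasis (1993), Bubeck and Mikulincer (2020) designed a trapping method of logarithmic depth in fixed dimension. They asked whether low-depth methods must do work exponential in $d$. On $\mathbb R^d$, the trapping method of Hollender and Zampetakis (2023) uses $O_d(T^{(d-1)/2})$ queries. On the cube, Zhou et al. (2025) proved that the work of trapping is nearly optimal among methods with $O(\log(1/\varepsilon))$ rounds.

*Observation 2:* This describes one end of the depth–work tradeoff, where $n$ is large enough to remove almost all sequential work.

**3. Neither is huge.** With $n$ queries, one can cover a ball of radius $\ell$ by a grid of spacing about $\ell/n^{1/d}$. The grid resolves function values up to $L\ell^2/n^{2/d}$, while the descent available in the ball may be only $\varepsilon\ell$. Comparing the two suggests about $T/n^{2/d}$ rounds. The random staircases used for lower bounds (Brânzei and Li, 2022; Zhou et al., 2025) give at most about $\sqrt T$ rounds, as Section 2.2 explains.

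*Observation 3:* For moderate $n$, these two estimates differ quadratically.

This leads to our **main research question**:

> For given $n$, $d$ and $T$, how much can parallel evaluation reduce the number of rounds needed to find a stationary point?

### 1.2 Contributions

♠ **The tradeoff.** Neither estimate above is the answer.

**Theorem 1.4** (Summary of Theorems 4.1 and 5.1). *There is a universal constant $C$ such that, for all $n\ge1$, $d\ge2$ and $T\ge2$,*
$$\frac{T^{-11/(d-1)}}{C\log T}\,\Psi-1\;\le\;R\;\le\;C\log^3T\,(\Psi+1).$$

For $d\ge\log T$, the two sides differ by a polylogarithmic factor. The speedup is $n^{3/d}$ until $n\approx T^{d/4}$, where about $T^{1/4}$ rounds remain. After that point, $R$ decreases only as $n^{-1/d}$.

♣ **New "worst-case" function.** We fit a long chain into a small dimension by nesting trenches of different widths (Section 3). Decoy trenches give the exponent $3$.

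♦ **Proof technique.** Our argument resembles an idea of Tyurin (2025), developed for communication lower bounds. He lets a link of the chain open only when $K$ conditions hold together, so that the luckiest of $n$ workers gains $n^{1/K}$ instead of $n$. This suggests a similar limit for a guess that must be right in $d-1$ coordinates at once. His proof also forces two routes to the next link to be slow simultaneously, and our decoys serve the same purpose. We do not use his function.

♥ **New method.** We improve the grid speedup from $n^{2/d}$ to $n^{3/d}$ (Section 5).

## 2 Preliminaries

Replacing $f$ by $x\mapsto(L/\varepsilon^2)f(\varepsilon x/L)$, we assume $L=\varepsilon=1$ and $\Delta=T$. We write $B(c,r)$ for a closed Euclidean ball and $\log$ for $\log_2$. The letter $C$ denotes universal constants, which may change between occurrences.

### 2.1 Family of parallel methods

A method chooses the $n$ points of each round as measurable functions of its random coins and all earlier answers. Its output is chosen in the same way. We make no span or zero-respecting assumption.

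### 2.2 Why the previous construction is not enough

The discussion here is only motivation. Lower bounds for local search hide a random descending path (Aldous, 1983), often using one coordinate as a clock (Zhang, 2006). Smooth versions dig a trench along the path, in a landscape that drains back to its start (Vavasis, 1993; Bubeck and Mikulincer, 2020; Hollender and Zampetakis, 2023).

A $1$-smooth trench of depth $D$ has width at least about $\sqrt D$. To hide a bend from $n$ workers, the next segment must be $\sigma\approx n^{1/d}$ times longer than this width. The trench descends at unit slope, so it has room for only $T/(\sigma\sqrt T)=\sqrt T/\sigma$ bends.

To go further, we repeatedly lower the terrain around the trench. This keeps its *relative* depth small, and hence keeps it narrow. The lowered terrain must then be hidden as well.

## 3 A New "Worst-Case" Function

Let $m=d-1$ and write points as $(x,\tau)\in\mathbb R^m\times\mathbb R$. We call $\tau$ the *time*. Fix an integer $\kappa\ge250$, put $\sigma=\kappa^2$, and fix a budget $T_0\ge\sigma^2$.

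### 3.1 Dishes and parameters

Let $\varphi(s)=1-3s^2+2s^3$ on $[0,1]$ and $\varphi(s)=0$ for $s\ge1$. The *dish* with centre $c$, radius $r\ge0$ and width $w$ is
$$x\mapsto\varphi\big((\|x-c\|-r)_+/w\big).$$
Its *floor* is $B(c,r)$, its *support* is $B(c,r+w)$, and its *wall* is $\{r<\|x-c\|<r+w\}$. A dish is *narrow* if $r=0$.

There are levels $j=0,\dots,J$. Level $j$ has a width $w_j$ and a range $e_j$.

- If $T_0<\sigma^4$, set $J=0$, $w_0=\sqrt{T_0}$, $e_0=\sigma w_0$ and $q=\lfloor\sqrt{T_0}/\sigma\rfloor$.
- If $T_0\ge\sigma^4$, set
$$w_0=\sigma^2,\qquad w_1=\sigma^{5/2},\qquad w_j=\sigma^{j+1}\ (j\ge2),\qquad e_j=\sigma^{j+3}.$$
Let $J\ge1$ be the largest integer with $w_{J-1}^2\le T_0$, and set $q=\lfloor T_0/w_{J-1}^2\rfloor$.

We will use the relations
$$w_j\le e_j/\sigma,\qquad e_j=\sigma e_{j-1},\qquad w_j=e_{j-1}/\sigma\ \ (j\ge2),\qquad e_0=\kappa w_1=\kappa^2w_0.\tag{1}$$

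If $J\ge1$, fix a maximal $10w_1$-separated set $a_1,\dots,a_N$ in $B(0,e_0)$. Comparing volumes gives
$$(\kappa/10)^m\le N\le\kappa^m.\tag{2}$$

### 3.2 The schedule

Level $j$ is a function $\Phi_j(x,\tau)$ built from dishes of width $w_j$. At every time there is a *stage* $k$. Levels $0,\dots,k$ are then narrow dishes with a common centre $p(\tau)$, and together they form the *head*.

Time is divided into phases of deterministic length. Within a phase, put $s=1-\varphi(\text{elapsed time}/\text{length})$. There are three kinds of phase.

- A *move* changes specified centres or radii to $(1-s)\,\text{old}+s\,\text{new}$.
- A *cut* of level $j$ has length $w_j$ and sets $\Phi_j=(1-s)\Phi^{\rm old}+s\Phi^{\rm new}$.
- A *pause* changes no dish.

All random choices below are independent and uniform.

A **block of level $0$** with parent centre $c'$ moves the head, at stage $0$, to $c'+u$ in time $e_0$, where $u\in B(0,e_0)$ is random. We call this block a *step*.

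A **block of level $j\ge1$** with parent centre $c'$ has six parts.

1. At stage $j$, move the head to $c=c'+u$ in time $e_j$, where $u\in B(0,e_j)$ is random. Pause for time $w_{j-1}$.
2. Pass to stage $j-1$. In time $e_{j-1}$, increase the radius of level $j$ from $0$ to $2e_{j-1}$. We call this dish a *lake*.
3. Run $q_j$ blocks of level $j-1$ with parent centre $c$. Here $q_1=\sigma$, and $q_j=w_{j-1}^2/w_{j-2}^2$ for $j\ge2$.
4. If $j\ge2$, move the head to $c+u'$ in time $e_{j-1}$, where $u'\in B(0,e_{j-1})$ is random. If $j=1$, run the decoy procedure below.
5. Cut level $j$ to the narrow dish centred at $p$.
6. Return to stage $j$ and pause for time $w_{j-1}$.

We call the vectors $u,u'$ *displacements*.

The **decoy procedure** runs at stage $0$. It draws $I\in[N]$, $o\in B(0,w_1)$, and $b_{i,l}\in B(0,e_0)$ for $i\in[N]$, $l\in[\sigma]$.

- (a) Move the head to $c+a_I+o$ in time $e_0$.
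- (b) Cut the lake to the sum of $N$ dishes of radius $2w_1$ centred at the points $c+a_i$. We call these dishes *tubes*.
- (c) In time $e_1$, move all tubes, taking tube $i$ to $c+\kappa a_i$.
- (d) For $l=1,\dots,\sigma$, move all tubes in time $e_0$, taking tube $i$ to $c+\kappa a_i+b_{i,l}$.

During (c) and (d), the head keeps the offset $o$ from the centre of tube $I$.

The full schedule starts at time $0$ with $p=0$ and stage $J$. It runs $q$ blocks of level $J$ with parent centre $0$. It then moves the head, in time $e_J$, to one last random displacement in $B(0,e_J)$. Let $\tau_{\rm end}$ be the total length and $S$ the total number of steps. The dishes are frozen outside $[0,\tau_{\rm end}]$.

**Lemma 3.1.** *The schedule satisfies:*

1. *Walls that share a point at the same time are concentric. In a cut, $\Phi^{\rm new}\le\Phi^{\rm old}$, and $p$ lies on the floor of a new dish.*
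2. *A block of level $j\ge1$ lasts at most $Cw_{j-1}^2$. Moreover, $\tau_{\rm end}\le CT_0\le Cw_J^2$ and $J\le\log T_0$.*
3. *$\frac14\big(T_0/\sigma^3+\sqrt{T_0}/\sigma\big)\le S\le T_0$.*

### 3.3 The function

We next define deterministic functions $\lambda_j(\tau)$, which distribute depth among the levels. Set $\lambda_0=0$.

Let $1\le j\le J$, and suppose parts 2–5 of a level-$j$ block occupy $[\tau_1,\tau_2]$. On this block, put $\lambda_j(\tau)=2(\tau-\tau_1)\chi(\tau)$. Here $\chi=1$ on $[\tau_1,\tau_2]$, it falls to zero across the two adjacent pauses with profile $\varphi$, and it vanishes beyond them. Outside level-$j$ blocks, $\lambda_j=0$.

Let $\lambda_{J+1}(0)=0$. Its derivative equals $2$ on $[-1,\tau_{\rm end}]$, vanishes outside $[-2,\tau_{\rm end}+1]$, and is linear on the two remaining intervals.

Finally, let $a(0)=0$ and $a'(\tau)=\max\{-1,\min\{1,2\tau+1\}\}$. Define
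$$F(x,\tau)=a(\tau)+\delta\sqrt{1+\|x\|^2}-\sum_{j=0}^JD_j(\tau)\,\Phi_j(x,\tau),\qquad D_j=Aw_j^2+\lambda_{j+1}-\lambda_j.\tag{3}$$

**Lemma 3.2.** *There are universal constants $A$ and $\delta\in(0,1)$ such that every realization of $F$ satisfies:*

1. *$F(0,0)-\inf F\le CT_0$.*
2. *$F$ is $C(J+1)$-smooth.*
3. *If $\|\nabla F(x,\tau)\|\le\delta/2$, then $\tau>\tau_{\rm end}$ and $\|x-p(\tau)\|\le\delta$.*

## 4 Lower Bound

**Theorem 4.1.** *Let $d\ge2$, $n\ge1$, $T\ge2$, and $\sigma_*=(nT^3)^{1/(d-1)}$. Under Assumptions 1.1–1.3,*
$$R+1\ge\frac1{C\log T}\left(\frac T{\sigma_*^3}+\frac{\sqrt T}{\sigma_*}\right).$$

If $n\le T^{d/2}$, then $\sigma_*\le n^{1/d}T^{3.5/(d-1)}$, which gives the lower bound in Theorem 1.4. If $n>T^{d/2}$, then $\Psi\le2$ and that bound is trivial.

## 5 An Algorithm Almost Matching the Lower Bound

**Theorem 5.1.** *For all $d,n\ge1$ and $T\ge2$, under Assumptions 1.1–1.3, $R\le C\log^3T\,(\Psi+1)$.*

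Set
$$\Lambda=\lceil\log T\rceil+10,\qquad\gamma=\frac1{4\Lambda},\qquad\rho=\min\left\{\frac{n^{1/d}}{50},T\right\},\qquad h_0=\frac{\gamma\rho}{32}.$$
If $h_0<1$, the method runs gradient descent. Otherwise it uses the *scales* $h_k=2^kh_0$, with *slopes* $\alpha_{h_k}=\frac12-(k+1)\gamma$.

The top scale $H$ is the largest $h_k$ not exceeding $\min\{\rho h_0/4,\sqrt T\}$. If there is none, $H=h_0$. There are at most $\Lambda$ scales, so all slopes are at least $1/4$.

For each $g>0$, fix a maximal $g$-separated set $\mathcal N_g\subset\mathbb R^d$. Write
$$\psi_{y,\alpha}(v)=f(v)+\alpha\|v-y\|,\qquad\eta(g)=2g^2+2g.$$

The method keeps a current point $y$, initially $0$, whose value it queries first. It has three operations.

**Sample$(h)$.** Set $y_h=y$. For $C\Lambda$ rounds, query $\lceil(3\rho)^d\rceil$ independent uniform points of $\mathcal N_h\cap B(y_h,\rho^2h)$ per round. Move to the minimizer of $\psi_{y_h,\alpha_h}$ among these points and $y_h$. Call the minimum value $\theta_h$.

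**Jump$(h)$.** Query $\mathcal N_h\cap B(y,\rho h+2h)$. Then, for $g=h,h/2,\dots,2h_0$:

- keep the queried points of $\mathcal N_g$ with $\psi_{y,1/2}\le f(y)+\eta(g)$;
- query the points of $\mathcal N_{g/2}\cap B(y,\rho h+2h)$ within distance $3g$ of a kept point.

Let $z$ minimize $\psi_{y,1/2}$ among these queried points and $y$. If $\|z-y\|\ge\rho h/2$, move to $z$. Otherwise call Finish$(z)$.

**Finish$(z)$.** Set $g=h_0$ and $\alpha=1/2$. While $g>1/100$:

- query $\mathcal N_{g/2}\cap B(z,\rho g/2)$;
- replace $z$ by the minimizer of $\psi_{z,\alpha+\gamma}$ among these points and $z$;
- replace $(g,\alpha)$ by $(g/2,\alpha+\gamma)$.

Output $z$.

A scale $h<H$ becomes *expired* at the start, whenever a larger scale is sampled, and whenever
$$f(y_h)-f(y)\ge\rho^2h/8.\tag{4}$$
Sampling it renews it, after which (4) is checked again. An unexpired scale is *cleared* once $f$ has decreased by at least $4h^2/\gamma$ since the end of its last Sample.

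**Main loop.** If some scale is expired, sample the largest expired scale. Otherwise call Jump$(h)$ for the smallest uncleared $h<H$, or Jump$(H)$ if there is none. Abort if a round would need more than $n$ queries.

Sampling before descending goes back to Aldous (1983) and Vavasis (1993). Finish is a form of the trapping arguments of Bubeck and Mikulincer (2020) and Hollender and Zampetakis (2023), including the gradual increase of the slope. The new element is the use of samples to bound the number of points kept by Jump.

## 6 Conclusion

We determined the parallel complexity of finding stationary points on $\mathbb R^d$, up to logarithmic factors, for every number of workers once $d\ge\log T$. In this range, any speedup beyond logarithmic factors requires a number of workers exponential in $d$.

In fixed dimension, our bounds determine the exponent of $T$ only up to $O(1/d)$, and the lower bound is vacuous for $d\le7$. We have not optimized the logarithms, and we do not treat constraints or noisy oracles.

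## A Proof Sketch

**Lower bound.** The level-$0$ trench has width $\sigma^2$, and each step has length about $\sigma^3$. A guess finds a later step with probability about $\sigma^{-m}$. So a method advances one step per round and descends about $\sigma^3$.

After $\sigma$ steps, the trench has gained depth $\sigma^4$, which is all its width allows. It hands this depth to level $1$ and starts again in a new, hidden lake. Higher levels are renewed in the same way.

The difficulty is at level $1$. Its width is $\sigma^{5/2}$, so a lake of radius $\sigma^3$ cannot hide its exit. We therefore supply about $\kappa^m$ exits, and only one of them leads on. Following the thin trench to the correct exit takes $\sigma$ rounds, and so does following the tubes to their ends. A shortcut must guess both the tube and a position in it. Each guess succeeds with probability about $\kappa^{-m}$, and the product is again $\sigma^{-m}$.

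**Upper bound.** Grid refinement is expensive only when many grid points have low values. A random sample finds such a set. After a further descent of about $h^2$, few points of $\mathcal N_h$ remain low, and this stays true over a distance of about $\rho^2h$. The extra descent takes about $h/\rho$ rounds, so the amortized descent per round is $\rho^2h/(h/\rho)=\rho^3$.

## B Properties of the Construction

### B.1 Proof of Lemma 3.1

**Part 1.** We claim that, from the end of its first move, a level-$j$ block with centre $c$ keeps the supports of levels $0,\dots,j$ inside $B(c,e_j)$. For $j=0$ this follows from $w_0\le e_0$.

Let $j\ge1$. The sub-block centres lie in $B(c,e_{j-1})$. By induction, the sub-blocks stay on the lake's floor $B(c,2e_{j-1})$. The moves between them do too, by convexity. For $j\ge2$, the exit move and the new dish of the final cut also lie on this floor, because $w_j\le e_{j-1}$. The lake's support has radius at most $3e_{j-1}\le e_j$.

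For $j=1$, the head in (a) and the tubes in (b) lie within distance $e_0+3w_1\le2e_0$ of $c$. Afterwards, the tubes lie within distance $\kappa e_0+e_0+3w_1\le e_1$. This proves the claim.

Tube centres are at least $10w_1$ apart in (b) and (c), and at least $8\kappa w_1$ apart in (d). So the tubes have disjoint supports. From (b) on, the ball $B(p,w_1)$ lies on the floor of tube $I$, and it contains both the head and the new dish of the final cut.

Thus any two dishes present at the same time are concentric, or have disjoint supports, or one is supported on the floor of the other. The new dishes of a cut are supported on old floors, and one of their floors contains $p$. Part 1 follows.

**Parts 2 and 3.** For $J=0$, we have $\tau_{\rm end}=(q+1)e_0\le2T_0$ and $S=q$. Part 3 follows because $T_0/\sigma^3\le\sqrt{T_0}/\sigma$.

For $J\ge1$, let $t_j$ be the length of a level-$j$ block. Then $t_1\le C\sigma^4=Cw_0^2$, and $t_j\le q_jt_{j-1}+Ce_j$ for $j\ge2$. Hence
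$$\frac{t_j}{w_{j-1}^2}\le\frac{t_{j-1}}{w_{j-2}^2}+\frac{Ce_j}{w_{j-1}^2}.$$
The ratio $e_j/w_{j-1}^2$ equals $1$ for $j\le3$ and $\sigma^{3-j}$ afterwards. It is summable, so $t_j\le Cw_{j-1}^2$.

It follows that $\tau_{\rm end}=qt_J+e_J\le CT_0$. The choice of $J$ gives $\sigma^{2J}\le T_0<w_J^2$. A level-$j$ block contains $w_{j-1}^2/\sigma^3$ steps, so $T_0/(2\sigma^3)\le S\le T_0/\sigma^3$. Since now $\sqrt{T_0}/\sigma\le T_0/\sigma^3$, Part 3 follows. ∎

### B.2 Proof of Lemma 3.2

By Lemma 3.1 and the pause lengths, for $1\le j\le J+1$,
$$|\lambda_j|\le Cw_{j-1}^2,\qquad|\lambda_j'|\le Cw_{j-1},\qquad\lambda_j'\text{ is }C\text{-Lipschitz}.$$
Choose $A$ large enough that $D_j\ge w_j^2$. Then
$$w_j^2\le D_j\le Cw_j^2,\qquad|D_j'|\le Cw_j,\qquad D_j'\text{ is }C\text{-Lipschitz}.\tag{5}$$
On $[0,\tau_{\rm end}]$ at stage $k$, we have $\lambda_j'=2$ for all $j>k$. Outside this interval, $k=J$. So at all times,
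$$D_j'=0\quad(k<j\le J),\qquad\sum_{j\le k}D_j'=\lambda_{k+1}'.\tag{6}$$

**Part 1.** We have $F(0,0)=\delta-A\sum_jw_j^2$. Since $0\le\Phi_j\le1$ and $a\ge-1/4$,
$$F\ge-\tfrac14+\delta-A\sum_jw_j^2-\lambda_{J+1}.$$
The gap is therefore at most $2\tau_{\rm end}+2\le CT_0$.

**Part 2.** On $[0,1]$,
$$|\varphi'(s)|=6s(1-s),\qquad1-\varphi(s)\le3s^2,\qquad\varphi(s)\le3(1-s)^2.\tag{7}$$
A dish is a $C^1$ function of $(x,c,r)$ with gradient norm at most $C/w$. Its Hessian vanishes off the wall. On the wall, the Hessian has norm at most
$$C\left(\frac{|\varphi''|}{w^2}+\frac{|\varphi'|}{w\|x-c\|}\right)\le\frac C{w^2},$$
because $s\le\|x-c\|/w$.

Every move changes centres and radii by at most $C$ times its length. That length is at least $w_j$ for every level $j$ that moves. Speeds are thus at most $C$, and accelerations are at most $C/w_j$. In a cut, $|s'|\le C/w_j$ and $|s''|\le C/w_j^2$. All these first derivatives in time vanish at the ends of a phase.

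Since the tubes are disjoint, we obtain $\|\nabla\Phi_j\|\le C/w_j$, and $\nabla\Phi_j$ is $C/w_j^2$-Lipschitz. By (5), each $D_j\Phi_j$ is $C$-smooth. The first two terms of (3) are also $C$-smooth.

**Part 3.** Suppose $\|\nabla F(x,\tau)\|\le\delta/2$, and let $k$ be the stage.

Each dish contributes to $\nabla_xF$ a vector pointing away from its centre. Call its norm the *force* of that dish. Only walls containing $x$ exert a force, and they are concentric by Lemma 3.1. The forces therefore add without cancellation. The second term of (3) has gradient norm at most $\delta$, so the total force is at most $2\delta$.

If $s=\|x-p\|/w_k<1$, then level $k$ exerts a force of at least $6w_ks(1-s)\ge3w_k\min\{s,1-s\}$. Hence
$$\|x-p\|\le\delta\qquad\text{or}\qquad\|x-p\|\ge w_k-\delta.$$

By (6),
$$\partial_\tau F=a'-\sum_{j\le k}D_j'\Phi_j+E_{\rm move}+E_{\rm cut}.$$
The term $E_{\rm move}$ comes from changing centres and radii. It is bounded by the total force times $C$, so $|E_{\rm move}|\le C\delta$. The term $E_{\rm cut}$ vanishes outside cuts. In a cut,
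$$E_{\rm cut}=D_{k+1}\,s'\,(\Phi^{\rm old}-\Phi^{\rm new})\ge0.$$

*Case 1: $\|x-p\|\ge w_k-\delta$.* For $\tau<0$, all dishes are centred at $0$. We would then have $\|\nabla_xF\|\ge\delta\|x\|/\sqrt{1+\|x\|^2}>\delta/2$. So $\tau\ge0$ and $a'=1$.

Here $\Phi_j=0$ for $j<k$, and $\Phi_k\le3\delta^2/w_k^2$ by (7). Thus $\partial_\tau F\ge1-C\delta$.

*Case 2: $\|x-p\|\le\delta$.* By (7), $1-\Phi_j\le3\delta^2/w_j^2$ for $j\le k$. In a cut, also $1-\Phi^{\rm new}\le3\delta^2/w_{k+1}^2$, since $p$ lies on a new floor. Using (5), (6) and $\sum_j1/w_j\le C$, we get
$$\partial_\tau F\le a'-\lambda_{k+1}'+C\delta.$$
For $\tau\le\tau_{\rm end}$, the right side is at most $-1+C\delta$.

Choose $\delta$ so that $C\delta\le1/2$ in both cases. Case 1 is then impossible, and Case 2 requires $\tau>\tau_{\rm end}$. ∎

## C Proof of Theorem 4.1

**(Step 1: Construction.)** Take $\kappa=\lceil250\sqrt{\sigma_*}\rceil$ and $T_0=T/(C_0\log T)$, where $C_0$ is a large constant. Then $\sigma\le C\sigma_*$ and
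$$(60/\sigma)^m\le\frac{10^{-3}}{nT^3}.\tag{8}$$
If $T_0<\sigma^2$, the theorem is trivial. Otherwise, let $\ell=C(J+1)$ be the smoothness bound from Lemma 3.2, and put
$$f(v)=\frac{4\ell}{\delta^2}\,F\!\left(\frac{\delta v}{2\ell}\right).$$
This function is $1$-smooth, and its gap is at most $C(J+1)T_0\le T$. Also, $\|\nabla f\|\le1$ exactly where the corresponding gradient of $F$ has norm at most $\delta/2$. We may therefore work with $F$.

Fix the coins of a method that uses $S-1$ rounds. Treat its output as a query in round $S$. There are at most $Q:=nS\le nT$ queries. We show that the method succeeds with probability less than $1/2$ over $F$.

**(Step 2: Reduction to lucky guesses.)** Order the random variables as they appear in the schedule. For $1\le t\le S$, let $V_t$ consist of:

- all variables up to and including the displacement of step $t$;
- the variables $b_{i,l}$ of the level-$1$ block containing step $t$, if $J\ge1$. We call this block *current*.

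Put $V_0=\emptyset$. The sets $V_t$ increase with $t$.

A dish in a given phase is *$t$-visible* if its centre throughout that phase is specified by $V_t$. Otherwise it is *$t$-hidden*. A time shared by two phases is assigned to the later one.

In the *reference run*, queries of round $t$ are answered using (3) with all $t$-hidden dishes deleted. The depths $D_j$ are deterministic. So the answers of round $t$ depend only on $V_t$, and the queries of round $t$ depend only on $V_{t-1}$.

Call a query $(x,\tau)$ in round $t$ *lucky* if $x$ lies in the support of a $t$-hidden dish at time $\tau$. A dish and its derivatives vanish off its support. Thus the real and reference runs agree until the first lucky query. By Lemma 3.2, a correct output is lucky, since the last displacement is not in $V_S$. It remains to prove the following.

**Lemma C.1.** *In the reference run, the probability that some query is lucky is at most*
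$$Q(J+2)(20/\sigma)^m+2S\sqrt{Q(60/\sigma)^m}.$$

**(Step 3: Proof of Lemma C.1.)** We repeatedly use one estimate. If $u$ is uniform in $B(0,e)$, the point $v$ is independent of $u$, and $\beta\ge1/2$, then
$$\mathbb P(\|v-\beta u\|\le r)\le(2r/e)^m.\tag{9}$$

Fix a query of round $t$. At its time there are at most $J$ lakes, at most one family of tubes, and some narrow dishes centred at $p$.

*Lakes.* A hidden level-$j$ lake has support radius at most $3e_j/\sigma$. Its own displacement is uniform in $B(0,e_j)$ and is not in $V_t$. By (9), the query hits it with probability at most $(6/\sigma)^m$.

*Tubes.* Hidden tubes belong to a later level-$1$ block. By (2), their supports have total volume at most that of a ball of radius $3\kappa w_1=3e_0$. They are all translated by that block's displacement, which is uniform in $B(0,e_1)$. The hit probability is at most $(3/\sigma)^m$.

*Narrow dishes whose position is governed by a displacement.* Suppose the head is in the second half of a move to a point $c'+u$, or is resting after that move. If the narrow dishes are hidden, then $u\notin V_t$, and $u$ has coefficient at least $1/2$ in $p$.

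Suppose instead that the head is in the first half of a hidden move, either one with a displacement or move (a). The preceding move is step $t$ or a later move. If that move has a displacement, the displacement is not in $V_{t-1}$ and has coefficient at least $1/2$ in $p$.

In both situations, let $e$ be the range of the displacement just identified. By (1), every narrow dish present has width at most $e/\sigma$. In particular, after the exit move of a level-$j$ block with $j\ge2$, the largest width is $w_j=e_{j-1}/\sigma$. So (9) gives probability at most $(2/\sigma)^m$.

Two situations remain, both involving the decoys.

*The head from the midpoint of (a) to the end of (d).* Write $c+z_i(\tau)$ for the centre of tube $i$, taking $z_i=a_i$ during (a). Then
$$p=\beta\,(c+z_I+o)+(1-\beta)p_0,\qquad\beta\ge\tfrac12,$$
where $p_0$ is the endpoint of the block's last step. If this dish is hidden, the query is independent of $(I,o)$.

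Condition on all other variables. A hit requires $z_I+o$ to be within $2w_0$ of a fixed point. The points $z_i$ are $10w_1$-separated, so at most one value of $I$ permits this. By (1) and (2), the probability is at most
$$\frac1N\left(\frac{2w_0}{w_1}\right)^m\le(20/\sigma)^m.$$

*Narrow dishes from the final cut of a level-$1$ block to the midpoint of the next move.* Their support is contained in $B(p,w_1)$, where
$$p=(1-s)(c+z_I+o)+sp_1,\qquad0\le s\le\tfrac12.\tag{10}$$
Here $z_i=\kappa a_i+b_{i,\sigma}$, the point $p_1$ is the destination of the next move, and $s=0$ before that move starts.

For an earlier block, these dishes are visible. For a later block, apply (9) to the displacement of $c$ to get probability at most $(2/\sigma)^m$.

All the cases so far contribute at most $Q(J+2)(20/\sigma)^m$. We now treat (10) for the current block, considering its $\sigma$ rounds together.

Condition on every variable except this block's $I$ and $b_{i,l}$. During these rounds, the reference run does not depend on $I$. Consider a query whose time lies between the start of (d) and the midpoint of the move following the block. Define
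$$\hat x=\frac{x-sp_1}{1-s}-c,$$
with $s$ as in (10), and $s=0$ before that move starts.

Call the query a *probe of tube $i$* if $\|\hat x-\kappa a_i\|\le4\kappa w_1$. These balls are disjoint, so each query probes at most one tube.

A query in the block's $l$-th round is a *shortcut for tube $i$* if its time is at or after the end of the $l$-th move in (d), and
$$\|\hat x-z_i(\tau)\|\le3w_1.$$
Here $z_i$ is frozen after (d). Every shortcut is a probe. A lucky query of the form (10) is a shortcut for tube $I$, because it satisfies $\|\hat x-z_I-o\|\le2w_1$.

Fix $i$ and $\nu>0$. Consider a modified run in which, in the block's $l$-th round, tube $i$ is also deleted from the end of its $l$-th move in (d) onward. It agrees with the reference run until the first shortcut for tube $i$.

In the modified run, the queries of round $l$ are independent of $b_{i,l},\dots,b_{i,\sigma}$. At any time eligible for a shortcut, one of these variables has coefficient at least $1/2$ in $z_i(\tau)$. By (9), each probe is a shortcut with probability at most $(6w_1/e_0)^m=(6/\kappa)^m$. Hence, in the reference run,
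$$\mathbb P(\text{a shortcut occurs among the first }\lfloor\nu\rfloor\text{ probes of tube }i)\le\nu\,(6/\kappa)^m.$$

The index $I$ is uniform and independent of these rounds. So tube $I$ receives at most $Q/N$ probes in expectation. By Markov's inequality, the probability of a shortcut for tube $I$ is at most
$$\frac Q{N\nu}+\nu\,(6/\kappa)^m.$$
Optimizing $\nu$ and using (2) bounds this by $2\sqrt{Q(60/\sigma)^m}$. There are at most $S$ level-$1$ blocks, which proves Lemma C.1.

**(Step 4: Conclusion.)** We have $S\le T$, $Q\le nT$ and $J+2\le3T$. By (8), the bound in Lemma C.1 is less than $0.1$.

Averaging over the method's coins, some realization of $F$ makes its success probability less than $0.1$. Therefore $R\ge S$, and Lemma 3.1(3) gives the theorem. ∎

## D Proof of Theorem 5.1

If $h_0<1$, then $\rho<128\Lambda$. Gradient descent takes $O(T)\le O(\Lambda^3T/\rho^3)$ rounds. Since $T/\rho^3+\sqrt T/\rho\le C(\Psi+1)$, this is sufficient. From now on, $h_0\ge1$ and $\rho\ge128\Lambda$.

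A ball of radius $r$ contains at most $(1+2r/g)^d$ points of $\mathcal N_g$. We also need the following fact.

**Lemma D.1.** *For all $z,y\in\mathbb R^d$, $g>0$ and $\alpha\in[0,1]$, there is $v\in\mathcal N_g$ with $\|v-z\|\le2g$ and $\psi_{y,\alpha}(v)\le\psi_{y,\alpha}(z)+\eta(g)$.*

*Proof.* Let $u$ be the unit vector along $\nabla f(z)$, or any unit vector if the gradient vanishes. By maximality, $\mathcal N_g$ has a point $v$ in $B(z-gu,g)$. Then $\|v-z\|\le2g$ and $\langle\nabla f(z),v-z\rangle\le0$. Smoothness gives $f(v)\le f(z)+2g^2$, and the distance term increases by at most $2g$. ∎

**(Step 1: Number of operations.)** In the main loop, $f$ never increases, and its total decrease is at most $T$. Each Jump$(h)$ that moves decreases $f$ by at least $\rho h/4$.

Scale $h$ expires through (4) at most $8T/(\rho^2h)$ times, since these events use disjoint portions of the descent. A scale is sampled only when no larger scale is expired. So between two consecutive samples of $h$, some scale $h'\ge h$ must expire through (4). Summing over $h'$, scale $h$ is sampled at most
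$$1+\frac{16T}{\rho^2h}$$
times. The total number of samples is at most $C\Lambda(\Psi+1)$.

For $h<H$, Jump$(h)$ is called only while $h$ is uncleared. After each sample of $h$, this happens at most $1+16h/(\gamma\rho)\le48h/(\gamma\rho)$ times before the next one. The number of such jumps is therefore at most
$$C\sum_{h<H}\left(\frac h{\gamma\rho}+\frac T{\gamma\rho^3}\right)\le C\Lambda^2(\Psi+1),$$
where we used $H\le\sqrt T$ whenever the sum is nonempty.

Since $H\ge\frac12\min\{\rho h_0/4,\sqrt T\}$, the number of calls to Jump$(H)$ is at most $1+4T/(\rho H)\le C\Lambda(\Psi+1)$.

Each operation takes $O(\Lambda)$ rounds. The total is $O(\Lambda^3(\Psi+1))$.

**(Step 2: The samples give certificates.)** The set sampled by Sample$(h)$ has at most $(3\rho^2)^d$ points. Rank them by $\psi_{y_h,\alpha_h}$. The probability of missing all of the best $\lceil\rho^d\rceil$ points is at most $e^{-C\Lambda}$. If there are fewer points than that, the next inequality is automatic.

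By a union bound, with probability at least $3/4$, every sample satisfies
$$\#\{v\in\mathcal N_h\cap B(y_h,\rho^2h):\psi_{y_h,\alpha_h}(v)<\theta_h\}\le\rho^d.\tag{11}$$
Assume this from now on.

**(Step 3: The method does not abort.)** Consider Jump$(h)$ from $y$, and a scale $g<h$. This scale is unexpired and cleared. Let $y'$ be the point reached by its last sample, so that $\psi_{y_g,\alpha_g}(y')=\theta_g$. Put $D=f(y')-f(y)\ge4g^2/\gamma$.

Every move since then was a jump or a sample at a smaller scale. Each such move decreased $f$ by at least $\alpha_g+\gamma$ times its length. Thus $\|y-y'\|\le D/(\alpha_g+\gamma)$. Since $\alpha_g+\gamma\le1/2$,
$$\psi_{y_g,\alpha_g}(y)\le\theta_g-D+\frac{\alpha_gD}{\alpha_g+\gamma}\le\theta_g-2\gamma D\le\theta_g-8g^2.$$
A point $v$ kept at scale $g$ has $\psi_{y,1/2}(v)\le f(y)+4g^2$. By the triangle inequality,
$$\psi_{y_g,\alpha_g}(v)\le\psi_{y_g,\alpha_g}(y)+4g^2<\theta_g.$$

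All moves have slope at least $1/4$, and (4) fails at scale $g$. Hence $\|y-y_g\|<\rho^2g/2$. Also,
$$\|v-y\|\le2\rho H\le\rho^2h_0/2.$$
So $v\in B(y_g,\rho^2g)$, and (11) shows that at most $\rho^d$ points are kept at scale $g$.

At the initial scale $h$, there are at most $(3\rho)^d$ points. Each kept point generates at most $13^d$ queries. Every round of Jump therefore has at most $(39\rho)^d\le n$ queries. Sample and Finish also use at most $n$ queries per round.

**(Step 4: Correctness.)** Let $z_*$ minimize $\psi_{y,1/2}$ over $B(y,\rho h)$. For each scale $g\le h$, take the point $v_g$ that Lemma D.1 gives for $z_*$.

The point $v_h$ is queried. Any queried $v_g$ passes the test for being kept, and $\|v_{g/2}-v_g\|\le3g$. By induction, $v_{h_0}$ is queried. Hence
$$\psi_{y,1/2}(z)\le\psi_{y,1/2}(z_*)+\eta(h_0).$$

If Jump calls Finish, then $B(z,\rho h_0/2)\subset B(y,\rho h)$. The triangle inequality gives
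$$f(v)+\alpha\|v-z\|\ge f(z)-\eta(g)\qquad\text{for all }v\in B(z,\rho g/2),\tag{12}$$
with $(g,\alpha)=(h_0,1/2)$.

We show that Finish preserves (12). Let $z'$ be its next point. Then $\psi_{z,\alpha+\gamma}(z')\le f(z)$. Together with (12), this gives
$$\|z'-z\|\le\eta(g)/\gamma\le\rho g/8,$$
where the last inequality uses $2g+2\le4h_0=\gamma\rho/8$.

Take any $v\in B(z',\rho g/4)$. The point of $\mathcal N_{g/2}$ that Lemma D.1 gives for $v$ lies in $B(z,\rho g/2)$, so it was queried. Thus
$$\psi_{z,\alpha+\gamma}(z')\le\psi_{z,\alpha+\gamma}(v)+\eta(g/2).$$
By the triangle inequality, (12) holds for $z'$ with parameters $(g/2,\alpha+\gamma)$.

Finish stops after at most $\Lambda$ iterations, with $g\le1/100$ and $\alpha\le3/4$. Suppose $\|\nabla f(z)\|>1$. Apply (12) at distance $32g\le\rho g/2$ from $z$ in the direction $-\nabla f(z)$. Smoothness gives
$$2g^2+2g\ge8g-512g^2.$$
This forces $g\ge6/514>1/100$, a contradiction. The output is therefore $1$-stationary. ∎
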